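\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\ball}{\mathbb B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\rK}{\mathrm K}
\newcommand{\HS}{\mathcal T_2}
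\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}

\title{Exponential mixing for the stochastic Navier-Stokes equations\\ in unbounded 2D domains with multiplicative or localised noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brze\'zniak, Motyl and Ondrej\'at proved that the 2D Navier-Stokes equations with multiplicative noise in a Poincar\'e domain have an invariant measure. Keeping only their Lipschitz condition on the noise, we prove that this measure is unique and mixing once finitely many directions are forced. The rate is polynomial in general, and exponential for additive, bounded and transport noise. We also prove exponential mixing, with no-slip boundary conditions and any viscosity, for an additive white noise acting only in an arbitrarily small disc.
\end{abstract}

\section{Introduction}

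For a dissipative SPDE in a bounded domain, an invariant measure is usually constructed by the Krylov-Bogoliubov method, and its uniqueness is often proved by coupling. Both steps use the compactness of the resolvent of the linear part. For the 2D Navier-Stokes equations (NSEs) we refer to the book \cite{KS12}, to \cite{HM} for degenerate noise on the torus, and to \cite{Od,FZ} for multiplicative noise.

In an unbounded domain this compactness is lost. If the Poincar\'e inequality holds, an invariant measure still exists. This was proved by Brze\'zniak and Li \cite{BL} for additive noise, and by Brze\'zniak, Motyl and Ondrej\'at \cite[Theorem 6.5]{BMO} for multiplicative noise. The latter proof works in the weak topology and does not address uniqueness.

Uniqueness was obtained later, for additive forces. Nersesyan \cite{N} proved exponential mixing in Poincar\'e domains for bounded non-degenerate forces, which are not white in time. For white noise, Nersesyan and Zhao \cite{NZ} proved polynomial mixing for the damped equations in $\R^2$. The work closest to ours is that of Zhao \cite{Zh}. It gives mixing at every polynomial rate in a no-slip channel, for additive $H^1$-valued noise acting on sufficiently many modes, and observes that the proof extends to Poincar\'e domains. It also treats solutions of infinite energy, which we do not consider.

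Less is known when the noise is localised in space, even in bounded domains. Shirikyan \cite{Sh} treated bounded forces. Liu, Xiang and Zhang \cite{LXZ} proved exponential mixing under slip boundary conditions, for a localised force that solves a stochastic heat equation. They leave open both the case of a force that is itself white in time and the no-slip condition.

Let us describe our results. In an open set $\cO\subset\R^2$, with viscosity $\nu>0$, damping $\alpha\ge0$ and no-slip boundary conditions, we consider
\begin{equation}\label{NS}
du+[Au+B(u)]\,dt=f\,dt+G(u)\,dW,\qquad u(0)=x\in H .
\end{equation}
The notation is explained in Section \ref{s2}. We assume that $\cO$ is a Poincar\'e domain or that $\alpha>0$. We also assume that $f\in V'$ and that $G$ is Lipschitz on $V$ with a constant $L<\sqrt2$, as in \cite{BMO}.
\begin{itemize}
\item An invariant measure exists (Theorem \ref{Texist}). The further hypotheses of \cite{BMO}, namely the growth condition (G1), the local continuity condition (G4) and the smoothness of $\partial\cO$, are not needed. The Poincar\'e inequality cannot be dropped when $\alpha=0$ (Appendix \ref{aB}).
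\item If the range of $G$ contains finitely many suitable directions, the invariant measure is unique and polynomially mixing. It is exponentially mixing if in addition $|G(u)^*u|^2\le C(1+\|u\|^2)$ (Theorem \ref{Tmult}). For additive noise this improves the finite-energy rates of \cite{NZ,Zh} from polynomial to exponential, with no assumption of smoothness or spatial decay on the noise.
\item In a regular connected domain, exponential mixing holds for an additive noise that acts only in an arbitrarily small disc, provided $f$ is close to the range of $G$, for instance $f=0$ (Theorem \ref{Tloc}). Finitely many Brownian motions suffice. To our knowledge this is new also for bounded domains.
\end{itemize}
Two questions remain unanswered. We do not know whether the rate is exponential for every non-degenerate $G$ of linear growth, nor whether the condition on $f$ can be removed when the noise is localised.

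The main new tool is Lemma \ref{Llyap}, which constructs a Lyapunov function measuring the distance to a compact subset of $V$. It turns the asymptotic compactness of the equation, usually derived from the energy equality as in \cite{Ro}, into a pointwise differential inequality. The flux of energy across one finite-dimensional cut need not be small, but its average over many cuts is. This averaging was suggested by the construction of quasicentral approximate units \cite{Ar}.

The other ingredients have predecessors. A Foia\c s-Prodi inequality governed by the distance in $V$ to a finite set appears in \cite{Zh}, where the time integral of that distance is controlled with polynomial tails. Our coupling argument follows ideas of \cite{Od,KS12,BKS}. The stabilisation of the linearised equation by a transformation of the noise comes from \cite{Sh,KNS,N}, and the use of quadratic variation in the adjoint equation from \cite{MP}.

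\begin{example}
Let $G_0$ be a Hilbert-Schmidt operator with dense range in $H$, let $\mathsf P$ be the Leray projection, and consider the noise
\[
G_0\,dW_0+\sum_i\mathsf P\bigl[(b_i\cdot\nabla)u+c_iu\bigr]\,d\beta_i .
\]
Here $b_i,c_i$ are bounded, the Wiener processes are independent, and $\sum_i|(b_i\cdot\nabla)u+c_iu|^2\le L^2\|u\|^2$ with $L<\sqrt2$. In an infinite channel, or in $\R^2$ with $\alpha>0$, Theorem \ref{Tmult} gives a unique, polynomially mixing invariant measure for every $f\in V'$. If $\operatorname{div}b_i=0$ and $c_i=0$, the mixing is exponential.
\end{example}

The paper is organised as follows. Sections \ref{s2} and \ref{s3} contain the notation, the assumptions and the basic properties of solutions. In Section \ref{s4} we construct the Lyapunov function and prove existence. Section \ref{s5} gives a criterion for mixing, which is applied to multiplicative noise in Section \ref{s6} and to localised noise in Section \ref{s7}. The appendices contain the proofs deferred from Section \ref{s3} and a counterexample.

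\section{Preliminaries}\label{s2}

Let $\cO\subset\R^2$ be a non-empty open set, and let $\cV(\cO)$ be the space of smooth divergence-free vector fields with compact support in $\cO$. Its closures in $L^2$ and $H^1$ are denoted by $H$ and $V$. Fields are extended by zero outside $\cO$. We write $(\cdot,\cdot)$ and $|\cdot|$ for the inner product and norm of $L^2$, and $\ball_R$ for the closed ball of $H$ with centre $0$ and radius $R$. Put
\[
(\!(u,v)\!)=\nu(\nabla u,\nabla v)+\alpha(u,v),\qquad \|u\|^2=(\!(u,u)\!).
\]
Except in Appendix \ref{aB}, we assume that for some $\lambda>0$
\begin{equation}\label{P}
\lambda|u|^2\le\|u\|^2,\qquad u\in V,
\end{equation}
and we use $\|\cdot\|$ as the norm of $V$. The self-adjoint operator in $H$ associated with $(\!(\cdot,\cdot)\!)$, and its extension $V\to V'$, are both denoted by $A$.

Let $b(u,v,w)=\int(u\cdot\nabla v)\cdot w$, $B(u,v)=b(u,v,\cdot)$ and $B(u)=B(u,u)$. By integration by parts and the Ladyzhenskaya inequality \cite{Te}, for $u,v,w\in V$,
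\begin{equation}\label{b}
b(u,v,w)=-b(u,w,v),\qquad |b(u,v,w)|\le c_b\,|u|^{\frac12}\|u\|^{\frac12}\,\|v\|\,|w|^{\frac12}\|w\|^{\frac12}.
\end{equation}
In particular, $\langle B(u)-B(v),w\rangle=b(w,u,w)=b(w,v,w)$ when $w=u-v$.

We fix an arbitrary orthonormal basis of $H$. Let $H_N$ be the span of its first $N$ vectors and $\Pi_N$ the orthogonal projection onto $H_N$.

\begin{lemma}\label{Lcomp}
Let $\cK\subset V$ be compact.
\begin{itemize}
\item[(a)] If $w_n\to0$ weakly in $V$, then $\sup\{|b(u,\psi,w_n)|:\psi\in\cK,\ \|u\|\le1\}\to0$.
\item[(b)] For every $\delta>0$ there are $N$ and $\kappa>0$ such that $|b(w,\psi,w)|\le\delta\|w\|^2+\kappa|\Pi_Nw|^2$ for all $\psi\in\cK$ and $w\in V$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\psi\in\cV(\cO)$ we have $|b(u,\psi,w_n)|\le|\nabla\psi|_{L^\infty}|u|\,|w_n|_{L^2(\operatorname{supp}\psi)}$, and the last factor tends to $0$ by the Rellich theorem. Approximating $\cK$ by a finite subset of $\cV(\cO)$ and using \eqref{b}, we get (a).

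If (b) fails, there are $\psi_n\in\cK$ and $w_n$ with $\|w_n\|=1$ and $|b(w_n,\psi_n,w_n)|>\delta+n|\Pi_nw_n|^2$. The left side is bounded, so $|\Pi_nw_n|\to0$. Hence $w_n\to0$ weakly in $V$, which contradicts (a).
\end{proof}

\section{Stochastic Navier-Stokes equations}\label{s3}

The space of Hilbert-Schmidt operators is denoted by $\HS$, and the norm of $\HS(\rK,H)$ by $|\cdot|$.

\begin{assumption}\label{A1}\leavevmode
\begin{description}
\item[(H.1)] Inequality \eqref{P} holds and $f\in V'$.
\item[(H.2)] $W$ is a cylindrical Wiener process on a separable Hilbert space $\rK$, defined on a stochastic basis satisfying the usual conditions.
\item[(H.3)] The map $G:V\to\HS(\rK,H)$ satisfies $|G(u)-G(v)|\le L\|u-v\|$ with $L<\sqrt2$.
\end{description}
\end{assumption}

This assumption is in force in Sections \ref{s3}--\ref{s7}. We put
\[
\eta=2-L^2,\qquad \gamma=\frac{\eta\lambda}8,\qquad \sigma=\limsup_{\|u\|\to\infty}\frac{|G(u)|^2}{\|u\|^2}<2,\qquad r_*=\min\Bigl\{\frac1\sigma-\frac12,\ \frac1{2\sigma}+\frac14\Bigr\}.
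\]
Thus $r_*>0$, and $r_*=\infty$ if $\sigma=0$. The function $\ell(u)=-2\|u\|^2+2\langle f,u\rangle+|G(u)|^2$ satisfies
\begin{equation}\label{ell}
\ell(u)\le-\tfrac\eta2\|u\|^2+C_0,\qquad |\ell(u)|+|G(u)|^2\le C_0(1+\|u\|^2)
\end{equation}
for some $C_0>0$. Exponential rates will be obtained under the additional condition
\begin{equation}\label{EN}
|G(u)^*u|_\rK^2\le C(1+\|u\|^2),\qquad u\in V.
\end{equation}
It holds for bounded $G$, for divergence-free transport noise, and for their direct sums.

A \emph{solution} is an adapted process with paths in $C([0,\infty);H)\cap L^2_\loc([0,\infty);V)$ that satisfies the integrated equation in $V'$. The next two results are proved in Appendix \ref{aA}.

\begin{prop}\label{Pwp}
Let $a\ge0$ be a bounded progressively measurable process. Let $F$ be a progressively measurable process with $\E\int_0^T|F|_{V'}^2dt<\infty$ for all $T$. For all $y\in H$ and $N$, the problem
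\begin{equation}\label{aux}
dv+[Av+B(v)+a\Pi_Nv]\,dt=F\,dt+G(v)\,dW,\qquad v(0)=y,
\end{equation}
has a unique solution. The solutions $u(t,x)$ of \eqref{NS} form a Markov family, and the semigroup $P_t\phi(x)=\E\phi(u(t,x))$ is Feller on $H$.
\end{prop}

\begin{lemma}\label{Lmom}
Let $U(x)=1+|x|^2$. Then $P_tU\le e^{-ct}U+C$ for some $c,C>0$. If $1<p<\frac12+\frac1\sigma$ and $R>0$, then
\[
\sup_{x\in\ball_R}\sup_{k\ge0}\E\Bigl[\sup_{k\le t\le k+1}U(u(t,x))^p+\Bigl(\int_k^{k+1}\|u(t,x)\|^2dt\Bigr)^p\Bigr]<\infty .
\]
\end{lemma}

\begin{definition}
Problem \eqref{NS} is \emph{mixing with rate} $\varrho$ if it has a unique invariant probability measure $\mu$ on $H$, and there is $C>0$ such that
\[
\Bigl|P_t\phi(x)-\int_H\phi\,d\mu\Bigr|\le C(1+|x|^2)\varrho(t),\qquad x\in H,\ t\ge0,
\]
for every $1$-Lipschitz function $\phi:H\to[-1,1]$. It is \emph{exponentially mixing} if this holds with $\varrho(t)=e^{-ct}$ for some $c>0$.
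\end{definition}

\section{A Lyapunov function and the existence of an invariant measure}\label{s4}

Let $\Psi(u)$ be a smooth function of $|u|^2$ and of finitely many coordinates $(u,e_j)$ with $e_j\in V$. The It\^o formula for $|u|^2$ and the finite-dimensional It\^o formula give, for a solution of \eqref{NS},
\[
d\Psi(u)=\cL\Psi(u)\,dt+(\Psi'(u),G(u)\,dW),
\]
where
\[
\cL\Psi(u)=\langle f-Au-B(u),\Psi'(u)\rangle+\tfrac12\operatorname{Tr}[G(u)^*\Psi''(u)G(u)] .
\]
In particular $\cL|u|^2=\ell(u)$.

\begin{lemma}\label{Llyap}
For every $\eps>0$ there are a compact set $\cK\subset V$ containing $0$ and a function $\Psi$ of the above type with the following properties. For some $c,C>0$ the map $u\mapsto\Psi'(u)-cu$ is bounded in $H$,
\[
\dist_H(u,\cK)^2\le\Psi(u)\le C|u|^2,\qquad u\in H,
\]
and
\begin{equation}\label{lyap}
\cL\Psi(u)\le\eps-\gamma\Psi(u)-\tfrac\eta8\dist_V(u,\cK)^2,\qquad u\in V.
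\end{equation}
\end{lemma}

\begin{proof}
Fix $\delta\in(0,1)$. Constants in Steps 1--4 do not depend on $\delta$.

\emph{Step 1. The basis.} Let $A_0=\varphi(A)$, where $\varphi(s)=(1+\delta)^j$ for $(1+\delta)^{j-1}<s\le(1+\delta)^j$, $j\in\mathbb Z$. Then $A\le A_0\le(1+\delta)A$. Since $\varphi$ is a step function, $H$ has an orthonormal basis $(e_j)\subset D(A)$ of eigenvectors of $A_0$. The form $(\!(u,v)\!)_0=(A_0^{1/2}u,A_0^{1/2}v)$ and its norm satisfy
\[
|(\!(u,v)\!)_0-(\!(u,v)\!)|\le\delta\|u\|\|v\|,\qquad \|u\|\le\|u\|_0\le\sqrt2\|u\| .
\]
Let $E_n$ be the projection onto $\operatorname{span}\{e_1,\dots,e_n\}$ and $Q_n=I-E_n$. These projections are orthogonal both in $H$ and for $(\!(\cdot,\cdot)\!)_0$.

\emph{Step 2. The cuts.} Put $s_0=1+4C_0/(\eta\lambda)$. By \eqref{ell}, $\ell(u)\le-\frac\eta4\|u\|^2$ when $|u|^2\ge s_0$. Choose $R\ge1$ and a smooth $\chi:[0,\infty)\to[0,1]$ with
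\[
\chi=1\text{ on }[0,s_0],\qquad \chi=0\text{ on }[R^2,\infty),\qquad |s\chi'(s)|+|s^2\chi''(s)|\le\delta .
\]
A slowly varying function of $\log s$ will do. Next choose an integer $m$ with $Rm^{-1/4}\le\delta$.

We now select $0=n_0<n_1<\dots<n_{m+1}$ inductively, writing $E^k=E_{n_k}$ and $Q^k=Q_{n_k}$. The set $E^{k-1}\ball_R$ is compact in $V$. We take $n_k$ so large that, for all $\psi\in E^{k-1}\ball_R$ and $u,w\in V$,
\begin{equation}\label{cuts}
|Q^kG(\psi)|\le\delta,\qquad|\langle f,Q^ku\rangle|\le\delta\|u\|,\qquad|b(u,\psi,Q^kw)|\le\delta\|u\|\|w\| .
\end{equation}
The first bound is possible because $G(E^{k-1}\ball_R)$ is compact in $\HS(\rK,H)$. The other two are possible by Lemma \ref{Lcomp}(a), since $Q_nw_n\to0$ weakly in $V$ for every bounded sequence $(w_n)$ in $V$. Define
\[
\cK=E^m\ball_R,\qquad q(u)=\frac1m\sum_{k=1}^m|Q^ku|^2,\qquad \tilde q(u)=\frac1m\sum_{k=1}^m\|Q^ku\|_0^2 .
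\]

\emph{Step 3. The averaged tail energy.} Let $u\in V\cap\ball_R$. We have
\[
\cL|Q^ku|^2=-2(\!(u,Q^ku)\!)-2b(u,u,Q^ku)+2\langle f,Q^ku\rangle+|Q^kG(u)|^2 .
\]
The first and third terms together are at most $-2\|Q^ku\|_0^2+C\delta(1+\|u\|^2)$. By (H.3) and \eqref{cuts},
\[
|Q^kG(u)|\le|G(u)-G(E^{k-1}u)|+\delta\le L\|Q^{k-1}u\|_0+\delta .
\]
Shifting the index of summation, we get
\[
\frac1m\sum_{k=1}^m|Q^kG(u)|^2\le L^2\tilde q(u)+\frac{2L^2}m\|u\|^2+C\delta(1+\|u\|^2).
\]
For the nonlinear term, put $u^k=(E^{k+1}-E^k)u$. By \eqref{b},
\[
b(u,u,Q^ku)=b(u,E^ku,u^k)+b(u,E^ku,Q^{k+1}u).
\]
Hence $|b(u,u,Q^ku)|\le(2c_bR^{1/2}|u^k|^{1/2}+\delta)\|u\|^2$. Since $\sum_k|u^k|^2\le R^2$, the Jensen inequality gives $\frac1m\sum_k|u^k|^{1/2}\le R^{1/2}m^{-1/4}$. By the choice of $m$ we conclude that
\begin{equation}\label{Lq}
\cL q(u)\le-\eta\,\tilde q(u)+C\delta(1+\|u\|^2),\qquad u\in V\cap\ball_R .
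\end{equation}

\emph{Step 4. Conclusion.} Write $\chi=\chi(|u|^2)$ and $T=\frac1m\sum_{k=1}^mE^k$. Let
\[
\Psi_0(u)=(1-\chi)|u|^2+\chi q(u)=|u|^2-\chi\,(Tu,u).
\]
Then, with $G=G(u)$,
\[
\cL\Psi_0=(1-\chi)\ell+\chi\cL q-(Tu,u)\bigl(\chi'\ell+2\chi''|G^*u|_\rK^2\bigr)-4\chi'(G^*u,G^*Tu)_\rK .
\]
Since $0\le T\le I$, the terms containing $\chi'$ or $\chi''$ are bounded by $C\delta(1+\|u\|^2)$. So \eqref{Lq} yields
\[
\cL\Psi_0\le-\tfrac\eta4\bigl[(1-\chi)\|u\|^2+\chi\tilde q(u)\bigr]+C_1\delta(1+\|u\|^2).
\]
Put $\delta_1=4C_1\delta/\eta$ and $\Psi=\Psi_0+\delta_1|u|^2$. By \eqref{ell},
\[
\cL\Psi\le C\delta-\tfrac\eta4\mathcal E(u),\qquad \mathcal E(u)=(1-\chi)\|u\|^2+\chi\tilde q(u)+\delta_1\|u\|^2 .
\]
By \eqref{P}, $\mathcal E\ge\lambda\Psi$. Moreover $0\in\cK$, and $E^mu\in\cK$ whenever $\chi\ne0$. Therefore $\mathcal E(u)\ge\dist_V(u,\cK)^2$ and $\Psi(u)\ge\dist_H(u,\cK)^2$. Choosing $\delta$ with $C\delta\le\eps$ proves \eqref{lyap}. The remaining properties are clear from the formula for $\Psi$.
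\end{proof}

For a compact set $\cK\subset V$ and $u=u(\cdot,x)$, put
\[
I_n=I_n(\cK)=\int_0^n\dist_V(u(t),\cK)^2dt+\sum_{k=1}^n\dist_H(u(k),\cK)^2 .
\]

\begin{prop}\label{Pconc}
For every $\eps>0$ there is a compact set $\cK\subset V$ containing $0$ such that $\E I_n\le\eps n+C|x|^2$ for all $n$ and $x$, and the following holds. For every $R>0$ and $0<r<r_*$,
\begin{equation}\label{conc}
\sup_{x\in\ball_R}\p\{I_j>\eps j\text{ for some }j\ge n\}\le Cn^{-r},\qquad n\ge1 .
\end{equation}
Under \eqref{EN}, the right side can be replaced by $Ce^{-cn}$ with $c>0$.
\end{prop}

\begin{proof}
Let $c_0=\min\{1-e^{-\gamma},\eta e^{-\gamma}/8\}$ and apply Lemma \ref{Llyap} with $\eps'=c_0\eps/8$. Apply the It\^o formula to $e^{\gamma(t-k)}\Psi(u(t))$ on $[k-1,k]$ and sum over $k\le n$. This gives
\begin{equation}\label{In}
c_0I_n\le\Psi(x)+\eps'n+M_n,\qquad M_t=\int_0^te^{\gamma(s-\lceil s\rceil)}(\Psi'(u),G(u)\,dW).
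\end{equation}
We have $d\langle M\rangle\le CU(u)(1+\|u\|^2)\,dt$. Let $1<p<\frac12+\frac1\sigma$. By Lemma \ref{Lmom} and the Burkholder-Davis-Gundy inequality, $M$ is a martingale and $\E|M_k-M_{k-1}|^p$ is bounded uniformly in $k$ and $x\in\ball_R$. The bound on $\E I_n$ follows.

For large $n$ we have $\Psi\le\eps'n$ on $\ball_R$. Then \eqref{In} shows that
\begin{equation}\label{event}
I_n>\eps n/2\quad\Longrightarrow\quad M_n\ge c_0I_n/2\ge2\eps'n .
\end{equation}
The Burkholder inequality gives $\E|M_n|^p\le Cn^{\max(1,p/2)}$. Hence $\p\{I_n>\eps n/2\}\le Cn^{-\min(p-1,p/2)}$, and the exponent can be taken arbitrarily close to $r_*$.

Under \eqref{EN} we have $|G(u)^*\Psi'(u)|_\rK^2\le C(1+\|u\|^2)$. As $\cK$ is bounded in $V$, it follows that $\langle M\rangle_n\le C(n+I_n)$. So for a small $\theta>0$, on the event $\{I_n>\eps n/2\}$,
\[
M_n-\tfrac\theta2\langle M\rangle_n\ge c_0I_n/4\ge\eps'n .
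\]
Since $\exp(\theta M-\frac{\theta^2}2\langle M\rangle)$ is a supermartingale, this event has probability at most $e^{-\theta\eps'n}$.

Finally, if $I_j>\eps j$ for some $j\in[2^in,2^{i+1}n]$, then $I_{2^{i+1}n}>\frac\eps2\,2^{i+1}n$. Summing over $i\ge0$ completes the proof in both cases.
\end{proof}

\begin{remark}\label{Rtight}
Call a family of coefficients $G$ \emph{tight} if they satisfy (H.3) with the same $L$, $\sup_G|G(0)|<\infty$, and $\sup_G|(I-\Pi_n)G(u)|\to0$ for each $u\in V$. For such a family, \eqref{ell} and \eqref{cuts} can be arranged for all members at once. Hence the set $\cK$ in Proposition \ref{Pconc} can be chosen the same for all of them. An example is the family of maps $G(\cdot)\Gamma$, where $G$ is fixed and $\Gamma$ runs over the linear contractions of $\rK$.
\end{remark}

\begin{theorem}\label{Texist}
Under Assumption \ref{A1}, problem \eqref{NS} has an invariant probability measure on $H$. Every such measure has a finite second moment.
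\end{theorem}

\begin{proof}
Let $\mu_n=\frac1n\int_0^nP_t^*\delta_0\,dt$ and $\delta>0$. By Proposition \ref{Pconc} with $x=0$, there are compact sets $\cK_j$ such that $\mu_n\{\dist_H(\cdot,\cK_j)>1/j\}\le\delta2^{-j}$ for all $n,j\ge1$. The set $\bigcap_j\{\dist_H(\cdot,\cK_j)\le1/j\}$ is closed and totally bounded. So $(\mu_n)$ is tight in the norm topology, and the Krylov-Bogoliubov theorem applies.

If $\mu$ is invariant, Lemma \ref{Lmom} gives $\int(U\wedge k)\,d\mu\le\int((e^{-ct}U+C)\wedge k)\,d\mu$. Letting $t\to\infty$ and then $k\to\infty$, we obtain $\int U\,d\mu\le C$.
\end{proof}

\section{A criterion for mixing}\label{s5}

\begin{definition}
A \emph{generalised coupling} from $(x,y)\in H\times H$ consists of a filtration $(\cF_n)_{n\ge0}$, adapted $H$-valued sequences $(u_n)$ and $(v_n)$ with $u_0=x$ and $v_0=y$, an adapted positive sequence $(\rho_n)_{n\ge1}$, and a stopping time $\tau\ge1$. We require that, for all bounded Borel $\phi$ and $n\ge1$,
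\begin{equation}\label{gc}
\E[\phi(u_n)\mid\cF_{n-1}]=P_1\phi(u_{n-1}),\qquad\E[\rho_n\phi(v_n)\mid\cF_{n-1}]=P_1\phi(v_{n-1}).
\end{equation}
\end{definition}

\begin{prop}\label{Pcrit}
Let $r>0$. Suppose that for every $R>0$ there are $C,c,p>0$ such that each pair $x,y\in\ball_R$ admits a generalised coupling with
\begin{gather}
\E|\log\rho_n|\le Ce^{-cn},\qquad 1\wedge|u_n-v_n|\le Ce^{-cn}\ \text{ on }\{n<\tau\},\label{c1}\\
\p\{\tau=\infty\}\ge p,\qquad\p\{n<\tau<\infty\}\le Cn^{-r}.\label{c2}
\end{gather}
Then \eqref{NS} is mixing with rate $(1+t)^{-r'}$ for every $r'\in(0,r)$. If $n^{-r}$ can be replaced by $e^{-cn}$, it is exponentially mixing.
\end{prop}

\begin{proof}
Fix a $1$-Lipschitz $\phi:H\to[-1,1]$. No constant below depends on $\phi$. Put $\Delta_t(x,y)=|P_t\phi(x)-P_t\phi(y)|$. Until the last paragraph, $t$ is an integer.

\emph{Step 1.} Run two independent copies of the chain with kernel $P_1$, started at $x$ and $y$. Let $\vartheta\ge0$ be the first time at which both lie in $\ball_R$. By Lemma \ref{Lmom} we can fix $R$ and $q<1$ so that the expectation of the sum of the two values of $U$ contracts by the factor $q$ outside $\ball_R\times\ball_R$. Then
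\begin{equation}\label{ret}
\p_{x,y}\{\vartheta>k\}\le q^k(U(x)+U(y)).
\end{equation}
Let $\mathsf d(t)=\sup_{x,y\in\ball_R}\Delta_t(x,y)\le2$. By the strong Markov property, for all $x,y\in H$,
\begin{equation}\label{sm}
\Delta_t(x,y)\le\E_{x,y}[\mathsf d(t-\vartheta);\vartheta\le t]+2\p_{x,y}\{\vartheta>t\}.
\end{equation}

\emph{Step 2.} Let $x,y\in\ball_R$, and take a generalised coupling as in the statement. The weights $m_n=1_{\{n<\tau\}}\prod_{k\le n}(1\wedge\rho_k)$ decrease from $m_0=1$ to a limit $m_\infty$. Since $\E\sum_k|\log\rho_k|$ is bounded, \eqref{c2} and the Chebyshev inequality give $\E m_\infty\ge p_0$ for a constant $p_0>0$. Also
\begin{equation}\label{mtail}
\E(m_n-m_\infty)\le\p\{n<\tau<\infty\}+\sum_{k>n}\E|\log\rho_k| .
\end{equation}
Define non-negative measures on $H$ by
\[
\mu_n(\Gamma)=\E[(m_{n-1}-m_n)1_\Gamma(u_n)],\qquad\mu_n'(\Gamma)=\E[(m_{n-1}\rho_n-m_n)1_\Gamma(v_n)].
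\]
By \eqref{gc}, both have mass $a_n=\E(m_{n-1}-m_n)$. Moreover $\mu_n\le P_n^*\delta_x$, and $\mu_n'\le P_n^*\delta_y$ because $m_{n-1}\rho_n\le\rho_1\cdots\rho_n$. Using \eqref{gc} at each step, we get
\begin{align*}
P_t\phi(x)&=\E[m_t\phi(u_t)]+\sum_{n=1}^t\int P_{t-n}\phi\,d\mu_n,\\
P_t\phi(y)&=\E[m_t\phi(v_t)]+\sum_{n=1}^t\int P_{t-n}\phi\,d\mu_n' .
\end{align*}
Let $\pi_n=a_n^{-1}\mu_n\otimes\mu_n'$, with $\pi_n=0$ if $a_n=0$. By \eqref{c1},
\[
\Delta_t(x,y)\le Ce^{-ct}+\sum_{n=1}^t\int\Delta_{t-n}\,d\pi_n .
\]
Put $\Theta(s)=\sum_n\int\p_{x',y'}\{n+\vartheta=s\}\,\pi_n(dx',dy')$ for $s\ge1$, and $\bar\Theta(t)=\sum_{s>t}\Theta(s)$. Then \eqref{sm} gives
\begin{equation}\label{ren}
\Delta_t(x,y)\le Ce^{-ct}+\sum_{s=1}^t\Theta(s)\,\mathsf d(t-s)+2\bar\Theta(t).
\end{equation}
The total mass of $\Theta$ is $\sum_na_n\le1-p_0$. The integrals of $U$ against $\mu_n$ and $\mu_n'$ are uniformly bounded, so \eqref{ret} yields $\bar\Theta(t)\le\sum_{n>t/2}a_n+Ctq^{t/2}$. By \eqref{mtail}, $\bar\Theta(t)$ is $O(t^{-r})$ in the first case and exponentially small in the second, uniformly in $x,y\in\ball_R$.

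\emph{Step 3.} Let $\omega(t)=(1+\delta t)^{r'}$ in the first case and $\omega(t)=e^{\delta t}$ in the second. In both cases $\omega(t)\le\omega(s)\omega(t-s)$. By the uniform bound on $\bar\Theta$, we can fix $\delta>0$ so small that $\sum_s\Theta(s)\omega(s)\le1-p_0/2$ for all $x,y\in\ball_R$, and $\omega(t)(e^{-ct}+\bar\Theta(t))\le C$. By \eqref{ren}, the number $Z_t=\max_{k\le t}\omega(k)\mathsf d(k)$ satisfies $Z_t\le C+(1-p_0/2)Z_t$. Hence $\mathsf d(t)\le C/\omega(t)$. Taking $\delta$ smaller if necessary, \eqref{ret} and \eqref{sm} give
\[
\Delta_t(x,y)\le C(U(x)+U(y))/\omega(t),\qquad x,y\in H .
\]

Integrate this in $y$ against an invariant measure $\mu$ from Theorem \ref{Texist}. This proves the required estimate for integer $t$. For other $t$, use $P_t=P_{t-\lfloor t\rfloor}P_{\lfloor t\rfloor}$ and Lemma \ref{Lmom}. Since $P_t\phi(x)\to\int\phi\,d\mu$ for all $x$, the invariant measure is unique.
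\end{proof}

\section{Mixing for Stochastic NSEs with multiplicative noise}\label{s6}

We say that $G$ is \emph{non-degenerate on $H_N$} if there is a Borel map $g$ from $V$ to the linear operators $H_N\to\rK$, bounded on $V\cap\ball_R$ for every $R$, such that
\[
G(u)g(u)h=h,\qquad u\in V,\ h\in H_N .
\]

\begin{theorem}\label{Tmult}
Let Assumption \ref{A1} hold. There is an integer $N$ such that, if $G$ is non-degenerate on $H_N$, then
\begin{itemize}
\item[(1)] problem \eqref{NS} is mixing with rate $(1+t)^{-r}$ for every $r\in(0,r_*)$;
\item[(2)] if in addition \eqref{EN} holds, it is exponentially mixing.
\end{itemize}
The same $N$ can be used for all coefficients $G$ in a tight family.
\end{theorem}

\begin{proof}
Let $c_1=8c_b^2/\eta$, and take $\cK$ from Proposition \ref{Pconc} with $\eps=\gamma/c_1$. Take $N$ and $\kappa$ from Lemma \ref{Lcomp}(b) with $\delta=\eta/8$. By Remark \ref{Rtight}, these choices can be made uniformly over a tight family. Write $d(u)=\dist_V(u,\cK)$ and $R_1=2\lambda^{-1/2}\max_{\psi\in\cK}\|\psi\|$.

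\emph{Step 1. A Foia\c s-Prodi inequality.} Let $x,y\in\ball_R$ and $u=u(\cdot,x)$. Let $v$ solve \eqref{aux} with $a=\kappa1_{\{|u|\le R_1\}}$ and $F=f+a\Pi_Nu$. For $w=u-v$, the It\^o formula and (H.3) give
\[
d|w|^2\le\bigl[-\eta\|w\|^2-2b(w,u,w)-2a|\Pi_Nw|^2\bigr]dt+dM,
\]
where $M$ is a local martingale. If $|u|\le R_1$, let $\psi\in\cK$ be a nearest point to $u$ in $V$. Then
\[
2|b(w,u,w)|\le2|b(w,\psi,w)|+2c_bd(u)|w|\|w\|\le\tfrac\eta2\|w\|^2+2\kappa|\Pi_Nw|^2+c_1d(u)^2|w|^2 .
\]
If $|u|>R_1$, then $\|u\|\le2d(u)$, and so $2|b(w,u,w)|\le\frac\eta2\|w\|^2+c_1d(u)^2|w|^2$. Since $\frac\eta2\|w\|^2\ge4\gamma|w|^2$, the process
\[
Y_t=|w(t)|^2\exp\Bigl(4\gamma t-c_1\int_0^td(u)^2ds\Bigr)
\]
is a non-negative local supermartingale. Thus $\p\{\sup_tY_t\ge s\}\le4R^2/s$ for $s>0$.

\emph{Step 2. The stopping time.} For $R_2>2R$, let $\tau_0=\inf\{t:|w(t)|\ge R_2e^{-\gamma t}\}$ and $\tau=\lceil\tau_0\rceil$. By \eqref{conc} and the bound on $\E I_n$, there is $k$, depending on $R$, such that with probability at least $3/4$ we have $I_j\le\eps j+k$ for all $j$. On this event $|w(t)|^2\le Y_te^{-3\gamma t+\gamma+c_1k}$. So we can fix $R_2$, depending on $R$, with $\p\{\tau=\infty\}\ge1/2$. In the same way,
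\[
\p\{n<\tau<\infty\}\le\p\{I_j>\eps j\text{ for some }j\ge n\}+\p\{\sup_tY_t\ge R_2^2e^{\gamma(n-1)}\}.
\]
Proposition \ref{Pconc} now gives \eqref{c2} for every $r<r_*$, and its exponential version under \eqref{EN}.

\emph{Step 3. The densities.} Define $\hat v$ in the same way as $v$, with $a$ replaced by $\hat a=a1_{\{t<\tau_0\}}$. By uniqueness, $\hat v=v$ on $[0,\tau_0]$. Put $\beta=\hat a\,g(\hat v)\Pi_N(u-\hat v)$. Whenever $\hat a\ne0$ we have $|\hat v|\le R_1+R_2$, and therefore $|\beta(t)|_\rK\le Ce^{-\gamma t}$. The process $\hat v$ solves \eqref{NS} with $dW$ replaced by $dW+\beta\,dt$. Let
\[
u_n=u(n),\qquad v_n=\hat v(n),\qquad\rho_n=\exp\Bigl(-\int_{n-1}^n(\beta,dW)_\rK-\frac12\int_{n-1}^n|\beta|_\rK^2dt\Bigr).
\]
The Girsanov theorem and the Markov property give \eqref{gc}. The bounds on $\beta$ and $w$ give \eqref{c1}. Proposition \ref{Pcrit} completes the proof.
\end{proof}

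\begin{remark}
If $G\in\HS(\rK,H)$ is constant and has dense range, we may choose the basis of Section \ref{s2} inside that range. Thus every additive noise with injective covariance is exponentially mixing, for every $f\in V'$ and every open set satisfying \eqref{P}.
\end{remark}

\section{Mixing for Stochastic NSEs with localised noise}\label{s7}

In this section we add the following hypotheses to Assumption \ref{A1}.

\begin{assumption}\label{A2}\leavevmode
\begin{description}
\item[(L.1)] $\cO$ is a connected uniform $C^2$ domain, bounded or not, or $\cO=\R^2$.
\item[(L.2)] $G\in\HS(\rK,V)$ is constant, and the closure of its range in $H$ contains $\cV(D)$ for some open disc $D\subset\cO$.
\item[(L.3)] $f\in H$ and $c_b\inf_{k\in\rK}|f+Gk|_{V'}<\sqrt\lambda$.
\end{description}
\end{assumption}

For example, let $GW=\sum_jb_j\beta_j\psi_j$, where $(\psi_j)\subset\cV(D)$ spans an $L^2$-dense subspace of $\cV(D)$, all $b_j\ne0$, and $\sum_jb_j^2\|\psi_j\|^2<\infty$. This noise vanishes outside $D$. Condition (L.3) then holds for $f=0$, and for every $f\in\cV(D)$ of any size.

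We use two results from the literature. First, (L.1) implies $D(A)\subset H^2(\cO)$, see \cite[Theorem III.2.1.1]{So}. The second is the following unique continuation theorem of Fabre and Lebeau \cite{FL} and Fabre \cite{Fa}; see also \cite{AC}.

\begin{theorem}\label{TUC}
Let $\cO\subset\R^2$ be open and connected, and $Q=\cO\times(0,T)$. Let $\mathbf a\in L^\infty_\loc(Q;\R^2)$ and $\mathbf c\in C([0,T];L^r_\loc(\cO;\R^{2\times2}))$ with $r>2$. Suppose that $v\in L^2(0,T;H^1_\loc(\cO))$ and $\pi\in L^2_\loc(Q)$ satisfy
\[
\partial_tv-\Delta v+(\mathbf a\cdot\nabla)v+\mathbf cv+\nabla\pi=0,\qquad\operatorname{div}v=0 .
\]
If $v=0$ in $D\times(0,T)$ for a non-empty open set $D\subset\cO$, then $v=0$ in $Q$.
\end{theorem}

\subsection{The linearised equation}

Let $X=\{z\in C([0,1];H)\cap L^2(0,1;V):z(0)=0\}$. The processes
\[
z_n(t)=\int_0^te^{-(t-s)A}G\,dW(n+s),\qquad t\in[0,1],\quad n\ge0,
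\]
are independent and have a common centred Gaussian law $\mathsf m$ on $X$. For $h\in L^2(0,1;\rK)$, put $z^h(t)=\int_0^te^{-(t-s)A}Gh(s)\,ds$.

Given $(x,z)\in H\times X$, let $\bar u\in L^2(0,1;V)\cap W^{1,2}(0,1;V')$ be the unique solution of
\[
\bar u'+A\bar u+B(\bar u+z)=f,\qquad\bar u(0)=x .
\]
Put $u=\bar u+z$ and $S(x,z)=u(1)$. The solutions of \eqref{NS} satisfy $u(n+1)=S(u(n),z_n)$.

The equation for $\bar u$ is polynomial in $(x,z,\bar u)$, and its linearisation in $\bar u$ is an isomorphism onto $L^2(0,1;V')\times H$. By the implicit function theorem, $S:H\times X\to H$ is smooth. Write $J\xi=\partial_xS(x,z)\xi$ and $\cD h=\partial_zS(x,z)z^h$. Then $J\xi+\cD h=w(1)$, where
\begin{equation}\label{lin}
w'+Aw+B(u,w)+B(w,u)=Gh,\qquad w(0)=\xi .
\end{equation}
By \eqref{b} and the Gronwall lemma, with $c_2=c_b^2/4$,
\begin{equation}\label{Lam}
|S(x,z)-S(y,z)|\le\Lambda(x,z)|x-y|,\qquad\Lambda(x,z)=\exp\Bigl(c_2\int_0^1\|u\|^2dt\Bigr).
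\end{equation}
In particular, the operator norm of $J$ satisfies $\|J\|\le\Lambda(x,z)$.

\begin{lemma}\label{Ldense}
For every $x\in H$ and $\mathsf m$-almost every $z$, the range of $\cD$ is dense in $H$.
\end{lemma}

\begin{proof}
Take $z=z_0$.

\emph{Step 1. The event of full probability.} Since $A^{1/2}G$ is Hilbert-Schmidt, almost surely $z\in L^2(0,1;D(A))\cap C([0,1];D(A^{5/8}))$, see \cite[Chapter 5]{DZ}. The Agmon inequality gives $|B(u)|^2\le C|u|\,|Au|\,\|u\|^2$. Hence
\[
\frac d{dt}\|\bar u\|^2+\frac12|A\bar u|^2\le C\bigl(|f|^2+|Az|^2\bigr)+C|u|^2\|u\|^2\bigl(\|\bar u\|^2+\|z\|^2\bigr).
\]
This is the usual $H^1$ estimate. Started at arbitrarily small times at which $\bar u\in V$, it gives $u\in C((0,1];V)\cap L^2_\loc((0,1];D(A))$. Therefore $B(u)\in L^4_\loc((0,1];H)$, and the Duhamel formula gives $u\in C((0,1];D(A^{5/8}))$. By interpolation, $D(A^{5/8})\subset H^{5/4}\subset L^\infty\cap W^{1,8/3}$. We have shown that, almost surely,
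\begin{equation}\label{reg}
u\in C((0,1];L^\infty\cap W^{1,8/3}),\qquad u-GW\in W^{1,2}_\loc((0,1];H).
\end{equation}

Let $t_i$ denote the points of the dyadic partitions of an interval $[a,b]\subset(0,1)$ with dyadic endpoints, and let $\Delta_i$ denote the increment over $[t_i,t_{i+1}]$. We regard $G$ as an operator into $L^2$. Almost surely, for all such intervals and all $\Xi$ in a countable dense subset of $L^2$, the sums $\sum_i|\Delta_iGW|^2$ stay bounded and $\sum_i(\Delta_iGW,\Xi)^2\to(b-a)|G^*\Xi|_\rK^2$. Approximation by step functions shows that, on this one event,
\begin{equation}\label{qv}
\sum_i(\Delta_iGW,\Xi(t_i))^2\to\int_a^b|G^*\Xi(t)|_\rK^2dt\qquad\text{for every }\Xi\in C([a,b];L^2).
\end{equation}
From now on we fix a sample point at which \eqref{reg} and \eqref{qv} hold.

\emph{Step 2. The adjoint equation.} Let $\zeta_1\in H$ be orthogonal to the range of $\cD$. Let $\zeta\in C([0,1];H)\cap L^2(0,1;V)$ solve the equation adjoint to \eqref{lin},
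\begin{equation}\label{adj}
-\langle\zeta',w\rangle+(\!(\zeta,w)\!)+b(u,w,\zeta)+b(w,u,\zeta)=0\quad(w\in V),\qquad\zeta(1)=\zeta_1 .
\end{equation}
Then $(\cD h,\zeta_1)=\int_0^1(Gh,\zeta)\,dt$, so $G^*\zeta(t)=0$ for all $t$. The trilinear terms in \eqref{adj} are bounded by $2|u|_{L^\infty}|\nabla\zeta||w|$. Maximal regularity therefore gives $\zeta\in W^{1,2}_\loc((0,1);H)\cap L^2_\loc((0,1);D(A))$. Consequently there is $\pi\in L^2_\loc(\cO\times(0,1))$ with
\begin{equation}\label{adj2}
-\partial_t\zeta-\nu\Delta\zeta+\alpha\zeta-(u\cdot\nabla)\zeta+\sum_k\zeta^k\nabla u^k+\nabla\pi=0,
\end{equation}
where superscripts denote components.

\emph{Step 3. $\zeta(t)$ is constant in $D$.} By (L.2), $\zeta(t)$ is orthogonal to $\cV(D)$. So it is curl-free in $D$. Being divergence-free, it is harmonic in $D$, and the matrix $\nabla\zeta$ is symmetric there.

Take $w=g\in\cV(D)$ in \eqref{adj}. The first two terms vanish, because $-\nu\Delta g+\alpha g\in\cV(D)$. By \eqref{b}, what remains is
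\[
(u(t),\Xi(t))=0,\qquad\text{where }\Xi(t)=(\nabla\zeta(t))g .
\]
Interior estimates for harmonic functions give $|\Xi(t)-\Xi(s)|\le C_g|\zeta(t)-\zeta(s)|$. Thus $\Xi\in W^{1,2}_\loc((0,1);L^2)$, and the identity holds for all $t\in(0,1)$. Taking increments, we obtain
\[
(\Delta_iGW,\Xi(t_i))=-(\Delta_i(u-GW),\Xi(t_i))-(u(t_{i+1}),\Delta_i\Xi).
\]
Functions of class $W^{1,2}$ have zero quadratic variation, so the sum of the squares of the right sides tends to $0$. By \eqref{qv}, $G^*\Xi(t)=0$ on $(0,1)$. Using (L.2) again, we find
\[
\int_Dg\cdot(\nabla\zeta(t))g=0,\qquad g\in\cV(D).
\]
Choose $g=n^{-1}\nabla^\perp(\psi\sin(n\,e\cdot\mathrm x))$, where $\psi\in C_c^\infty(D)$, $e\in\R^2$ and $\mathrm x$ is the space variable. Letting $n\to\infty$ gives $\int\psi^2\,e^\perp\cdot(\nabla\zeta)e^\perp=0$. As $\psi$ and $e$ are arbitrary and $\nabla\zeta$ is symmetric, $\nabla\zeta=0$ in $D$. Thus $\zeta(t)=\mathbf k(t)$ in $D$, with $\mathbf k\in W^{1,2}_\loc((0,1);\R^2)$.

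\emph{Step 4. Unique continuation.} The field $\zeta-\mathbf k$ solves \eqref{adj2} with the pressure
\[
\pi+(\alpha\mathbf k-\mathbf k')\cdot\mathrm x+u\cdot\mathbf k\in L^2_\loc .
\]
After reversing and rescaling time, \eqref{reg} allows us to apply Theorem \ref{TUC} on each compact subinterval of $(0,1)$. Hence $\zeta(t)=\mathbf k(t)$ in all of $\cO$. The extension of $\zeta(t)$ by zero belongs to $H^1(\R^2)$ and has zero gradient, so it vanishes. By continuity, $\zeta_1=0$.
\end{proof}

\begin{lemma}\label{Lstab}
If the range of $\cD$ is dense at $(x,z)$, there is a finite-rank operator $\Phi:H\to L^2(0,1;\rK)$ such that $\|J+\cD\Phi\|<e^{-\lambda/4}$ at $(x,z)$.
\end{lemma}

\begin{proof}
Choose $\psi:[0,1]\to V$ measurable with finitely many values, such that $2c_b^2\int_0^1\|u-\psi\|^2dt\le\lambda/4$. Apply Lemma \ref{Lcomp}(b) to the set of these values, with $\delta=1/4$. The solution of \eqref{lin} with $h=0$ then satisfies
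\[
\frac d{dt}|w|^2\le\bigl(-\lambda+2c_b^2\|u-\psi\|^2\bigr)|w|^2+2\kappa|\Pi_Nw|^2 .
\]
Hence $|J\xi|^2\le e^{-3\lambda/4}|\xi|^2+C\int_0^1|\Pi_Nw|^2dt$. If $\xi\to0$ weakly along a sequence, then $w(t)\to0$ weakly for each $t$, and the integral tends to $0$ by dominated convergence. It follows that
\[
\limsup_{n\to\infty}\|J(I-\Pi_n)\|\le e^{-3\lambda/8}.
\]
For a fixed large $n$, the density of the range lets us approximate $-J\Pi_n$ in norm by operators $\cD\Phi$ with $\Phi$ of finite rank.
\end{proof}

\subsection{One step of the coupling}

\begin{lemma}\label{Lstep}
Let $\cC\subset H$ be compact and $\delta>0$. There are open sets $\cU\supset\cC$ in $H$ and $\cG$ in $H\times X$, and constants $d_0,C>0$, with the following properties.
\begin{itemize}
\item[(a)] $\mathsf m\{z:(x,z)\in\cG\}\ge1-\delta$ for all $x\in\cU$.
\item[(b)] Let $z=z_0$. For $x,y\in H$ with $|x-y|\le d_0$ there are random variables $z'\in X$ and $\rho>0$, jointly measurable in $(x,y,W|_{[0,1]})$, such that $z'$ has law $\mathsf m$ under $\rho\,\p$, $\E|\log\rho|\le C|x-y|$, and
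\[
|S(x,z)-S(y,z')|\le\begin{cases}e^{-\lambda/8}|x-y|&\text{if }(x,z)\in\cG,\\2\Lambda(x,z)|x-y|&\text{otherwise.}\end{cases}
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\cG_0$ be the set of points at which the conclusion of Lemma \ref{Lstab} holds. For each of them, fix an operator $\Phi$ and an open ball $\cB$ centred there, such that on the concentric ball $3\cB$ we have $\|J+\cD\Phi\|<e^{-\lambda/4}$ and the second derivative of $S$ is bounded.

By Lemmas \ref{Ldense} and \ref{Lstab}, for each $x\in\cC$ there is a compact $Z_x\subset X$ with $\mathsf m(Z_x)>1-\delta$ and $\{x\}\times Z_x\subset\cG_0$. Finitely many of the balls cover $\{x\}\times Z_x$. Their union contains a product $\cU_x\times O_x$ of open sets with $x\in\cU_x$ and $Z_x\subset O_x$. Finitely many sets $\cU_x$ cover $\cC$, and we let $\cU$ be their union. Let $\cB_1,\dots,\cB_l$ be all the balls used for these points, $\Phi_1,\dots,\Phi_l$ the corresponding operators, and $\cG=\bigcup_i\cB_i$. Then (a) holds.

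Choose Lipschitz functions $\chi_i\ge0$ vanishing outside $2\cB_i$, with $\sum_i\chi_i\le1$ everywhere and $\sum_i\chi_i=1$ on $\cG$. Put
\[
\Phi(x,z)=\sum_i\chi_i(x,z)\Phi_i,\qquad z'=z+z^h,\quad\text{where }h=\Phi(x,z)(y-x).
\]
If all $\chi_i(x,z)$ vanish, then $z'=z$ and we use \eqref{Lam}. Otherwise, for small $d_0$, the Taylor formula gives
\[
|S(y,z')-S(x,z)|\le\bigl(\|J+\cD\Phi(x,z)\|+Cd_0\bigr)|x-y| .
\]
By convexity,
\[
\|J+\cD\Phi(x,z)\|\le e^{-\lambda/4}\sum_i\chi_i+\Bigl(1-\sum_i\chi_i\Bigr)\Lambda(x,z).
\]
This proves the inequality in (b) for small $d_0$.

It remains to construct $\rho$. Let $h_1,\dots,h_k$ be an orthonormal basis of the sum of the ranges of the $\Phi_i$. Put $\xi_j=\int_0^1(h_j,dW)_\rK$ and $z^\perp=z-\sum_j\xi_jz^{h_j}$. Then $\xi$ is a standard Gaussian vector in $\R^k$, independent of $z^\perp$. For fixed $x,y,z^\perp$, passing from $z$ to $z'$ replaces $\xi$ by $\xi+\Upsilon(\xi)$. Both the supremum norm and the Lipschitz constant of $\Upsilon$ are at most $C|x-y|$, which is at most $1/2$ for small $d_0$. So $\xi\mapsto\xi+\Upsilon(\xi)$ is a bi-Lipschitz bijection of $\R^k$. Set
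\[
\rho=\det(I+\Upsilon'(\xi))\exp\bigl(-\xi\cdot\Upsilon(\xi)-\tfrac12|\Upsilon(\xi)|^2\bigr),
\]
and $\rho=1$ on the null set where $\Upsilon'$ does not exist. By the change of variables formula, $z'$ has law $\mathsf m$ under $\rho\,\p$. Finally, $|\log\rho|\le C|x-y|(1+|\xi|)$.
\end{proof}

\subsection{Exponential mixing}

\begin{theorem}\label{Tloc}
Under Assumptions \ref{A1} and \ref{A2}, problem \eqref{NS} is exponentially mixing. If $(\Gamma_N)$ are finite-rank orthogonal projections of $\rK$ increasing to the identity, the same is true with $G$ replaced by $G\Gamma_N$, for all sufficiently large $N$.
\end{theorem}

\begin{proof}
Condition \eqref{EN} holds, so the exponential form of Proposition \ref{Pconc} is available.

\emph{Step 1. Most steps contract.} Let $\cK_0$ be given by Proposition \ref{Pconc} with $\eps=\lambda/(64c_2)$. Put
\[
a_0=\log2+\lambda/8+2c_2\max_{\psi\in\cK_0}\|\psi\|^2,\qquad\delta=\lambda/(128a_0).
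\]
For $j\ge1$, let $\cK_j$ be given by the same proposition with $\eps=\delta2^{-j}j^{-2}$. Define
\[
\cC_i=\bigcap_{j=1}^i\{x\in H:\dist_H(x,\cK_j)\le1/j\},\qquad\cC=\bigcap_{i\ge1}\cC_i .
\]
The set $\cC$ is compact. Take $\cU,\cG,d_0$ from Lemma \ref{Lstep}. Then $\cC_i\subset\cU$ for some $i$. Indeed, a sequence $x_i\in\cC_i\setminus\cU$ would be totally bounded, and would have a limit point in $\cC\setminus\cU$.

Call an integer $k\ge0$ \emph{bad} if $(u(k),z_k)\notin\cG$. Let $N_n$ be the number of bad $k<n$, and put
\[
\Sigma_n=\sum_{k<n,\ k\text{ bad}}\bigl(\lambda/8+\log(2\Lambda(u(k),z_k))\bigr).
\]
Since $\|u\|^2\le2\dist_V(u,\cK_0)^2+2\max_{\cK_0}\|\psi\|^2$, we have
\[
\Sigma_n\le a_0N_n+2c_2I_n(\cK_0),\qquad N_n\le1+\sum_{j=1}^ij^2I_n(\cK_j)+N_n',
\]
where $N_n'$ counts the bad $k<n$ with $u(k)\in\cU$. By Lemma \ref{Lstep}(a) and the Azuma-Hoeffding inequality, $\p\{N_n'>2\delta n\}\le e^{-\delta^2n/2}$. Together with Proposition \ref{Pconc}, this shows that for large $n$ we have $N_n\le4\delta n$ and $2c_2I_n(\cK_0)\le\lambda n/32$ outside an exponentially small event. Hence, for every $R_1>0$,
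\begin{equation}\label{Sig}
\sup_{x\in\ball_{R_1}}\p\{\Sigma_n>\lambda n/16\}\le Ce^{-cn}.
\end{equation}
For each fixed $n$, $\E\Sigma_n$ is bounded on $\ball_{R_1}$. So there is $k_1=k_1(R_1)\ge0$ with
\begin{equation}\label{Sig2}
\inf_{x\in\ball_{R_1}}\p\{\Sigma_n\le\lambda n/16+k_1\text{ for all }n\}\ge1/2 .
\end{equation}

\emph{Step 2. Bringing two solutions together.} Fix $R>0$. We claim that there is $R_1$ with the following property. For every $d_1>0$ there are an integer $T\ge1$ and $p_1>0$ such that, for all $x,y\in\ball_R$,
\begin{equation}\label{irr}
\p\{|u(T,x)|\le R_1,\ |u(T,x)-u(T,y)|\le d_1\}\ge p_1 .
\end{equation}
By (L.3), there are $k\in\rK$ and $\theta\in(0,1)$ such that $\tilde f=f+Gk$ satisfies $\frac{1+\theta}{1-\theta}c_b^2|\tilde f|_{V'}^2<\lambda$. Put $\tilde z(t)=\int_0^te^{-(t-s)A}G(dW-k\,ds)$. Then $\tilde u=u(\cdot,x)-\tilde z$ solves $\tilde u'+A\tilde u+B(\tilde u+\tilde z)=\tilde f$. By the Ladyzhenskaya and Young inequalities,
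\[
\frac d{dt}|\tilde u|^2+(1-\theta)\|\tilde u\|^2\le|\tilde f|_{V'}^2+C_\theta|\tilde z|_{L^4}^4(1+|\tilde u|^2).
\]
Consider the event on which $\sup_{[0,T]}|\tilde z|$, $\int_0^T\|\tilde z\|^2dt$ and $C_\theta\int_0^T|\tilde z|_{L^4}^4dt$ are all at most $1$. It has positive probability, by the Cameron-Martin theorem and because a centred Gaussian measure on a separable Banach space charges every ball about the origin. On this event the Gronwall lemma gives
\[
\sup_{t\le T}|u(t,x)|\le R_1,\qquad\int_0^T\|u(t,x)\|^2dt\le\frac{1+\theta}{1-\theta}|\tilde f|_{V'}^2T+C,
\]
with $R_1$ and $C$ independent of $T$ and of $x\in\ball_R$. By \eqref{b},
\[
|u(T,x)-u(T,y)|^2\le4R^2\exp\Bigl(-\lambda T+c_b^2\int_0^T\|u(t,x)\|^2dt\Bigr).
\]
On our event the right side is at most $d_1^2$ if $T$ is large. This proves \eqref{irr}.

\emph{Step 3. The coupling.} Take $k_1=k_1(R_1)$ and $d_1=d_0e^{-k_1}$. For $x,y\in\ball_R$, let $u_n=u(n,x)$. For $n\le T$, put $v_n=u(n,y)$ and $\rho_n=1$. If the event in \eqref{irr} fails, put $\tau=T$. Otherwise put
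\[
\tau=T+\inf\{n\ge1:\Sigma_n'>\lambda n/16+k_1\},
\]
where $\Sigma_n'$ is the sum $\Sigma_n$ computed for the trajectory started at time $T$.

For $T\le n<\tau$, apply Lemma \ref{Lstep}(b) to $(u_n,v_n)$ and the noise on $[n,n+1]$. This gives $z_n'$ and $\rho_{n+1}$, and we set $v_{n+1}=S(v_n,z_n')$. For $n\ge\tau$, set $v_{n+1}=S(v_n,z_n)$ and $\rho_{n+1}=1$. The construction is legitimate because, by induction,
\[
|u_{T+n}-v_{T+n}|\le d_1e^{-\lambda n/8+\Sigma_n'}\le d_0e^{-\lambda n/16}\qquad\text{for }T+n<\tau .
\]
Lemma \ref{Lstep}(b) now gives \eqref{gc} and \eqref{c1}. By the Markov property, \eqref{Sig2} and \eqref{irr} give $\p\{\tau=\infty\}\ge p_1/2$, and \eqref{Sig} gives $\p\{n<\tau<\infty\}\le Ce^{-cn}$. Proposition \ref{Pcrit} proves the first assertion.

\emph{Step 4. Finitely many Brownian motions.} The operators $G$ and $G\Gamma_N$, $N\ge1$, form a tight family. By Remark \ref{Rtight}, we may use the same $\cK_j$, $\delta$ and $\cC$ for all of them. The map $S$ does not depend on $G$.

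The inequality in Lemma \ref{Lstab} is strict. So, in the proof of Lemma \ref{Lstep} for $G$, each $\Phi$ may be chosen with values in $L^2(0,1;\Gamma_N\rK)$ for some $N$, before its ball is chosen. Only finitely many of these operators are used. Hence part (b) of that lemma holds for $G\Gamma_N$ when $N$ is large.

Since $|G-G\Gamma_N|\to0$, the laws $\mathsf m_N$ of the corresponding stochastic convolutions converge weakly to $\mathsf m$ on $X$. The finitely many sets $O_x$ are open and satisfy $\mathsf m(O_x)>1-\delta$. So part (a) also holds for large $N$, and so does (L.3). Steps 1--3 use (L.1) and (L.2) only through Lemma \ref{Lstep}. They therefore apply to $G\Gamma_N$.
\end{proof}

\appendix
\section{Well-posedness and moment estimates}\label{aA}

\begin{proof}[Proof of Proposition \ref{Pwp}]
We use the existence and uniqueness theorem of Neelima and \v Si\v ska \cite[Section 2]{NS}, in its case $\alpha=p_0=2$, $\beta=0$. It states that $dv=\mathbb A_t(v)\,dt+G(v)\,dW$ is uniquely solvable if $\mathbb A$ is progressively measurable and hemicontinuous, and if, for some $\theta,C>0$ and a non-negative $\mathfrak f\in L^1((0,T)\times\Omega)$,
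\begin{gather*}
2\langle\mathbb A_t(u)-\mathbb A_t(v),u-v\rangle+|G(u)-G(v)|^2\le C(1+\|v\|^2)|u-v|^2,\\
2\langle\mathbb A_t(v),v\rangle+|G(v)|^2+\theta\|v\|^2\le\mathfrak f_t+C|v|^2,\qquad|\mathbb A_t(v)|_{V'}^2\le\mathfrak f_t+C\|v\|^2 .
\end{gather*}
Replace $B(v)$ in \eqref{aux} by $B_R(v)=\chi_R(v)B(v)$, where $\chi_R(v)=\min\{1,R/|v|\}$. We have $|v|\,|\chi_R(u)-\chi_R(v)|\le2|u-v|$. Hence, with $w=u-v$,
\[
|B_R(v)|_{V'}\le c_bR\|v\|,\qquad\langle B_R(v),v\rangle=0,\qquad|\langle B_R(u)-B_R(v),w\rangle|\le3c_b\|v\||w|\|w\| .
\]
Since $L^2<2$, the three conditions hold for the truncated equation.

The It\^o formula for $|v|^2$ and the Burkholder-Davis-Gundy inequality bound $\E[\sup_{t\le T}|v|^2+\int_0^T\|v\|^2dt]$ independently of $R$. Solutions with different $R$ agree until they leave the smaller ball. So they define a global solution of \eqref{aux}.

For two solutions $v_1,v_2$ of \eqref{aux}, possibly with different initial data, the process $|v_1-v_2|^2\exp(-C\int_0^t\|v_1\|^2ds)$ is a non-negative local supermartingale if $C$ is large. This gives pathwise uniqueness and continuity in probability with respect to the initial datum, hence the Feller property. Uniqueness in law and the Markov property follow in the standard way, see \cite{On} and \cite[Chapter 9]{DZ}.
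\end{proof}

\begin{proof}[Proof of Lemma \ref{Lmom}]
Let $1\le p<\frac12+\frac1\sigma$, so that $(2p-1)\sigma<2$. By \eqref{P},
\[
\cL U^p\le pU^{p-1}\bigl[-2\|u\|^2+2\langle f,u\rangle+(2p-1)|G(u)|^2\bigr]\le-cU^{p-1}(1+\|u\|^2)+C .
\]
After localisation, this gives $P_tU^p\le e^{-ct}U^p+C$, with a smaller $c$. It also gives a bound on $\E\int_k^{k+1}U^{p-1}(1+\|u\|^2)\,dt$, uniform in $k$ and $x\in\ball_R$.

The quadratic variation on $[k,k+1]$ of the martingale part of $U(u)^p$ is at most
\[
C\sup_{[k,k+1]}U^p\cdot\int_k^{k+1}U^{p-1}(1+\|u\|^2)\,dt .
\]
The Burkholder-Davis-Gundy and Young inequalities then bound $\E\sup_{[k,k+1]}U^p$. Finally, by \eqref{ell},
\[
\frac\eta2\int_k^{k+1}\|u\|^2dt\le|u(k)|^2+C_0+2\int_k^{k+1}(u,G(u)\,dW).
\]
The $p$-th moment of the last term is at most $C\E[\sup_{[k,k+1]}U\cdot\int_k^{k+1}(1+\|u\|^2)\,dt]^{p/2}$. We conclude by localisation and the Young inequality.
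\end{proof}

\section{Necessity of the Poincar\'e inequality}\label{aB}

Here $V$ carries the $H^1$ norm. With this norm, the proof of Proposition \ref{Pwp} for additive noise does not need \eqref{P}.

\begin{prop}
Let $\alpha=0$ and suppose that \eqref{P} fails for every $\lambda>0$. There is $f\in H$ such that, for every constant $G\in\HS(\rK,H)$, problem \eqref{NS} has no invariant probability measure on $H$.
\end{prop}

\begin{proof}
The point $0$ belongs to the spectrum of $A$ and is not an eigenvalue. So there is a sequence $(\psi_n)\subset V$, orthonormal in $H$, with $\|\psi_n\|\le2^{-n}$. Put $f=\sum_n\psi_n/n$.

For fixed $x$, the energy identity gives $\E|u(t)|^2+\E\int_0^t\|u\|^2ds\le C(1+t)^2$. By \eqref{b}, $|b(u,u,\psi_n)|\le c_b2^{-n}|u|\|u\|$. Testing the equation against $\psi_n$, we obtain
\[
\E\bigl|(u(t),\psi_n)-t/n\bigr|\le|x|+C2^{-n}(1+t)^{5/2}+|G|\,t^{1/2}.
\]
For $t=n^3$ the right side is $O(n^{3/2})$, while $t/n=n^2$. Hence $|u(n^3,x)|\to\infty$ in probability, for every $x$. By dominated convergence, an invariant measure would give mass zero to every ball $\ball_R$, which is impossible.
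\end{proof}

\end{document}
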